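# Planar self-affine sets and measures without box or quantization dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit self-affine sets in ℝ² whose Hausdorff, lower box and upper box dimensions are all different, and strongly separated examples in ℝ³. This answers two questions of Banaji. The sets carry self-affine measures whose quantization dimensions and $L^q$-spectra do not exist. Conversely, we prove that every planar self-affine set satisfying the strong open set condition has a box dimension. This settles the existence problem for the box dimension of self-affine sets in every ambient dimension, both with and without strong separation.

## 1. Introduction

Let $\nu$ be a compactly supported probability measure on $\mathbb R^d$. For $0<r\le\infty$ put
$$e_{n,r}(\nu)=\inf_{\#S\le n}\|\operatorname{dist}(\cdot,S)\|_{L^r(\nu)}.$$
The quantization dimensions $\underline D_r(\nu)$ and $\overline D_r(\nu)$ are the lower and upper limits of $\log n/(-\log e_{n,r}(\nu))$. For $r=\infty$ they are the lower and upper box dimensions of the support. A dimension *exists* if its lower and upper values agree. The $L^q$-spectrum is defined through
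$$\beta_n(q)=\frac{\log\sum_Q\nu(Q)^q}{\log 2^n},$$
where $Q$ runs over the dyadic cubes of side $2^{-n}$ and positive mass.

A *self-affine set* is the attractor $K=\bigcup_i f_i(K)$ of finitely many invertible affine contractions. A *self-affine measure* is the probability measure $\nu=\sum_i p_i\,f_i\nu$ given by a positive probability vector. The *strong separation condition* (SSC) says that the sets $f_i(K)$ are disjoint. The weaker *strong open set condition* (SOSC) asks for a bounded open set $U$ meeting $K$ whose images $f_i(U)$ are disjoint subsets of $U$.

### Previous results

Kesseböhmer, Niemann and Zhu [KNZ] determined $\overline D_r$, for $0<r<\infty$, from $\limsup_n\beta_n$. Using [PS, Fe], they deduced that the quantization dimension exists for all self-conformal measures, with arbitrary overlaps. Existence is also known for some self-affine measures, such as those on Bedford–McMullen carpets [KZ]. The natural next question is whether it holds for all self-affine measures.

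For $r=\infty$ this is the folklore conjecture that every self-affine set has a box dimension (see [Ju, Question 1.3] and [BKK, Question 1.5]). The box dimension is known to exist in many cases, including:

- self-similar sets [Fa89];
- almost all translations, under a norm bound [Fa88];
- planar box-like sets with the rectangular open set condition [Fr], and certain triangular carpets [KS];
- strongly irreducible planar systems with the SOSC [BHR], with exponential separation [HR], or of upper box dimension at most one [BKK].

Non-existence was first found in larger classes of sets [Ju, BBFLX]. In December 2026, Banaji [Ba] disproved the conjecture in $\mathbb R^3$, and under the SSC in $\mathbb R^d$ for $d\ge4$. His construction uses the third coordinate in an essential way. He asks whether the conjecture holds in the plane, and whether it holds in $\mathbb R^3$ under the SSC [Ba, Open Questions 1.4 and 1.5]. He also raises the separated planar case.

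### New results

**Theorem A.** *Let $m\ge h\ge2$ be integers, let $0<\varepsilon<1$, and put*
$$\alpha=2-\frac hm,\qquad \gamma=2-\frac h{m+h-1}>\alpha .$$
*For every $d\ge2$ there are a self-affine set $K\subset\mathbb R^d$, satisfying the SSC if $d\ge3$, and a self-affine measure $\nu$ with support $K$, such that:*

1. *$\dim_HK\le1+\varepsilon$, $\ |\underline{\dim}_BK-\alpha|\le\varepsilon$, and $\overline{\dim}_BK\ge\gamma$.*
2. *$\underline D_r(\nu)\le\alpha+\varepsilon$ and $\overline D_r(\nu)\ge\gamma-\varepsilon$ for all $r\in[\varepsilon,\infty]$.*
3. *$\liminf_n\beta_n(q)\le(1-q)(\alpha+\varepsilon)$ and $\limsup_n\beta_n(q)\ge(1-q)(\gamma-\varepsilon)$ for all $q\in[0,1-\varepsilon]$.*

For $m>h$ and small $\varepsilon$, the three dimensions in (1) are distinct. For large $m=h$, the gap between the two box dimensions exceeds any given number below $1/2$.

**Theorem B.** *Every self-affine set $K\subset\mathbb R^2$ satisfying the SOSC has a box dimension.*

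*Suppose in addition that the linear parts are upper triangular, with diagonal entries of moduli $a_i,c_i$, and are not simultaneously diagonalizable. Let $s$ be the dimension of the projection of $K$ to the $y$-axis, and put $\varphi^t(a,c)=a^{\min(t,1)}c^{\max(t-1,0)}$. Then $\dim_BK=\max(s_1,s_2)$, where*
$$\sum_i\varphi^{s_1}(a_i,c_i)=1,\qquad \sum_i c_i^{\,s}a_i^{\,s_2-s}=1. \tag{1.1}$$

The strongly irreducible case of Theorem B is due to [BHR]. The main new case is the triangular one, where no ordering of $a_i$ and $c_i$ is assumed.

Self-affine systems on the line are self-similar. Theorems A and B, together with [Fa89] and [KNZ], therefore give the following.

**Corollary C.**

1. *All self-affine sets in $\mathbb R^d$ have a box dimension if and only if $d=1$.*
2. *All strongly separated self-affine sets in $\mathbb R^d$ have a box dimension if and only if $d\le2$.*
3. *Fix $r\in(0,\infty]$. All self-affine measures on $\mathbb R^d$ have a quantization dimension of order $r$ if and only if $d=1$.*

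### Method

As in [Ba], our translations involve a Liouville number. Many cylinders are then distinct at some scales and effectively coincide at others. The choice of this number and of the two sequences of scales follows [Ba], and the lift to a separated system is standard.

The new ingredient is a shear combined with two opposite kinds of contraction, which takes the place of the third coordinate. One family of maps generates a vertical segment. The other turns this segment into many almost horizontal segments, which fill a thin strip at the exceptional scales. At the other scales we must control every interleaving of the two families. We do so by cutting each word where its horizontal eccentricity is greatest. The same cut gives the upper bound in Theorem B.

**Notation.** $\mathcal N(E,\delta)$ is the least number of axis-parallel squares of side $\delta$ covering $E$. For a word $w=w_1\dots w_n$ we write $|w|=n$ and $f_w=f_{w_1}\circ\dots\circ f_{w_n}$, and $A_w$ is the linear part of $f_w$. Constants denoted by $C$ or implied by $\lesssim$ do not depend on the scale or the word.

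## 2. A covering lemma

Let $A_i$ be finitely many upper triangular $2\times2$ matrices. Let $a_i,c_i\in(0,1)$ be the moduli of the first and second diagonal entries, and let $b_i$ be the upper right entry. Define $a_w,b_w,c_w$ in the same way for $A_w$. Expanding the product gives
$$|b_w|\le\sum_{j=1}^{n} a_{w_1\dots w_{j-1}}|b_{w_j}|\,c_{w_{j+1}\dots w_n}\le C|w|\,c_w\max_{u\text{ prefix of }w}\frac{a_u}{c_u}. \tag{2.1}$$

Put
$$\sigma(w)=\min_{w=uv}c_ua_v,$$
where empty factors are allowed. Fix a splitting $w=w'w''$ attaining the minimum. Since $c_ua_v=a_wc_u/a_u$, the prefix $w'$ maximizes $a_u/c_u$. In particular every prefix $u$ of $w''$ satisfies $a_u\le c_u$. With (2.1) this gives
$$a_{w'}\ge c_{w'},\qquad a_{w''}\le c_{w''},\qquad |b_{w'}|\le C|w|a_{w'},\qquad |b_{w''}|\le C|w|c_{w''}. \tag{2.2}$$
Directly from the definition,
$$\sigma(w)\le\min(a_w,c_w),\qquad \sigma(wi)=\min(a_i\sigma(w),c_{wi})\ge\min(a_i,c_i)\,\sigma(w). \tag{2.3}$$

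**Lemma 1.** *Let $E\subset\mathbb R^2$ be bounded. Suppose that for all $0<\rho\le1$ its $y$-projection can be covered by $O(\rho^{-s})$ intervals of length $\rho$. Then for every nonempty word $w$,*
$$\mathcal N(A_wE,\sigma(w))\lesssim|w|\,\frac{a_{w'}}{c_{w'}}\Big(\frac{c_{w''}}{a_{w''}}\Big)^s,\qquad \mathcal N(A_wE,a_w)\lesssim|w|\Big(\frac{c_{w''}}{a_{w''}}\Big)^s .$$

*Proof.* Cover $E$ by $O((c_{w''}/a_{w''})^s)$ rectangles of bounded width and of height $a_{w''}/c_{w''}$. By (2.2), $A_{w''}$ maps each of them into a rectangle of width $O(|w|a_{w''})$ and height $a_{w''}$. Again by (2.2), $A_{w'}$ maps this into a rectangle of width $O(|w|a_w)$ and height $\sigma(w)$. Both bounds follow, because $a_w/\sigma(w)=a_{w'}/c_{w'}\ge1$. ∎

## 3. The counterexample

### 3.1 Construction

Fix integers $m\ge h\ge2$ and $M,N\ge2$. Put $\kappa=\log2/\log N$. For $t\in[0,1]$ consider the invertible contractions
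$$H_{\mathbf i}(x,y)=\Big(\frac{x+y+i_0+i_1t+\dots+i_{m-1}t^{m-1}}{N},\ \frac y{N^h}\Big),\qquad \mathbf i\in\{0,\dots,N-1\}^m,$$
$$V_i(x,y)=\Big(\frac x{N^M},\ \frac{y+i}N\Big),\qquad i\in\{0,\dots,N-1\}.$$
They map $R=[0,m+1]\times[0,1]$ into itself. Their attractor $K_t\subset R$ contains the segment $I=\{0\}\times[0,1]$, which is the attractor of the maps $V_i$.

Our set is $K=K_\tau$, where
$$\tau=\sum_{j\ge1}N^{-j!}.$$
Let $\nu$ be the self-affine measure on $K$ with weight $1/(2N^m)$ on each $H_{\mathbf i}$ and weight $1/(2N)$ on each $V_i$.

**Proposition 2.** *We have*
$$\dim_HK\le1+\sqrt{m/M}+\kappa,\qquad \alpha-\frac1M\le\underline{\dim}_BK\le\alpha+\frac1M+\kappa,\qquad \overline{\dim}_BK\ge\gamma .$$
*Moreover, for $0<r\le\infty$ and $0\le q<1$,*
$$\overline D_r(\nu)\ge\frac{\gamma}{1+\kappa/r},\qquad \limsup_n\beta_n(q)\ge(1-q)\gamma-q\kappa .$$

For example, $(m,h,M,N)=(3,2,48,2^{20})$ gives
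$$\dim_HK\le1.3,\qquad 1.31<\underline{\dim}_BK<1.41,\qquad \overline{\dim}_BK\ge1.5 .$$

The proof occupies the rest of §3.1 and §§3.2–3.6. Constants may depend on $m,h,M,N$, but not on $t$.

The *type* of a word $w$ is the word $\omega$ in the letters $H,V$ obtained by forgetting the digits. The linear part of $f_w$ depends only on $\omega$. It is the corresponding product $A_\omega$ of
$$A_H=\begin{pmatrix}N^{-1}&N^{-1}\\0&N^{-h}\end{pmatrix},\qquad A_V=\begin{pmatrix}N^{-M}&0\\0&N^{-1}\end{pmatrix}.$$
If $\omega$ has $p$ letters $H$ and $v$ letters $V$, then $a_\omega=N^{-\xi}$ and $c_\omega=N^{-\eta}$, where
$$\xi=p+Mv,\qquad \eta=hp+v .$$

The translation parts of the maps $H_{\mathbf i}$ are horizontal, and both matrices preserve the horizontal direction. Hence
$$f_w(z)=A_\omega z+(u_t(w),0)+g(w). \tag{3.1}$$
Here $g(w)$ depends only on $\omega$ and on the digits of the $V$-letters, and
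$$u_t(w)=\sum_{j:\ \omega_j=H}a_{\omega_1\dots\omega_j}\sum_{l=0}^{m-1}i_{j,l}\,t^l,$$
where $(i_{j,l})_l$ is the digit vector of the $j$-th letter. Since $a_{\omega_1\dots\omega_j}\le N^{-j}$,
$$0\le u_t(w)\le m,\qquad |u_t(w)-u_{t'}(w)|\le m^2|t-t'|. \tag{3.2}$$
The points $f_w(0)$ form a dense subset of $K_t$. So the Hausdorff distance between $K_t$ and $K_{t'}$ is at most $m^2|t-t'|$.

The partial sum $\tau_j=\sum_{i\le j}N^{-i!}$ has denominator $N^{j!}$ in lowest terms, since its numerator is $1$ modulo $N$. Also
$$|\tau-\tau_j|\le2N^{-(j+1)!}. \tag{3.3}$$

### 3.2 Scales at which $K$ is small

**Lemma 3.** *If $t\in[0,1]$ is rational with denominator $Z$, then for all $n\ge1$,*
$$\mathcal N(K_t,N^{-n})\lesssim n\,Z^{2m}\,2^n\,N^{(\alpha+1/M)n}.$$

*Proof.* For $w$ of type $\omega$, the number $u_t(w)\in[0,m]$ is an integer multiple of $Z^{-(m-1)}N^{-\xi}$. It also takes at most $N^{mp}$ values. By (3.1), the number of distinct maps of type $\omega$ is therefore
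$$\lesssim Z^mN^{\,v+\min(mp,\,\xi)}. \tag{3.4}$$

Apply §2 to the matrices $A_H,A_V$. Stop each infinite sequence of types at its first prefix $\omega$ with $\sigma(\omega)\le N^{-n}$. By (2.3), the stopped words have length at most $n$ and satisfy $\sigma(\omega)\gtrsim N^{-n}$. None is a prefix of another, so there are at most $2^n$ of them.

Fix a stopped word with its splitting $\omega=\omega'\omega''$. Mark the quantities $p,v,\xi,\eta$ of the two factors by primes. Then
$$\eta'+\xi''=n+O(1),\qquad \xi'\le\eta' .$$
A map of type $\omega$ is a map of type $\omega'$ composed with a map of type $\omega''$. By (3.4), the number of such maps is
$$\lesssim Z^{2m}\,N^{v'+\xi'}\,N^{v''+\min(mp'',\,\xi'')}.$$
By Lemma 1 with $s=1$, the image of $R$ under any one of them is covered by $\lesssim nN^{\eta'-\xi'}N^{\xi''-\eta''}$ squares of side $N^{-n}$. Multiplying, and using $\eta''=hp''+v''$, we cover all these images by $\lesssim nZ^{2m}N^{T}$ squares, where
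$$T=(\eta'+v')+\big(\xi''+\min(mp'',\xi'')-hp''\big).$$

Since $Mv'\le\xi'\le\eta'$, the first bracket is at most $(1+1/M)\eta'$. Since $hp''\ge\frac hm\min(mp'',\xi'')$ and $h\le m$, the second bracket is at most $(2-h/m)\xi''=\alpha\xi''$. As $\alpha\ge1$, we get $T\le(\alpha+1/M)n+O(1)$. Summing over the stopped words proves the lemma. ∎

Take $t=\tau_j$ and $n=(j+1)!$. Then $Z=N^{n/(j+1)}$. By (3.2) and (3.3), $K$ lies within $O(N^{-n})$ of $K_t$. Letting $j\to\infty$ in Lemma 3 gives
$$\underline{\dim}_BK\le\alpha+1/M+\kappa .$$

### 3.3 Scales at which $K$ is large

Let $k=j!$ with $j$ large. As $w$ runs over the words of type $H^k$, the numbers $u_t(w)$ run over
$$N^{-k}(n_0+n_1t+\dots+n_{m-1}t^{m-1}),\qquad n_0,\dots,n_{m-1}\in\{0,\dots,N^k-1\}.$$
A nonzero integer polynomial vanishing at $\tau_j$ has leading coefficient divisible by $N^k$. So for $t=\tau_j$ these numbers are $N^{mk}$ distinct multiples of $N^{-mk}$. By (3.2) and (3.3), for large $j$,
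$$X_k:=\{u_\tau(w):w\text{ of type }H^k\}\ \text{ has $N^{mk}$ elements and is $\tfrac12N^{-mk}$-separated.} \tag{3.5}$$

Put
$$l=(m+h-2)k,\qquad n=k+l,\qquad \delta=N^{-n}.$$
Let $\mathcal W$ be the set of words of type $H^kV^l$. It has $L=N^{mk+l}=\delta^{-\gamma}$ elements.

**Lemma 4.** *The points $f_w(0)$, $w\in\mathcal W$, are pairwise at least $\delta/8$ apart, and $\operatorname{diam}f_w(K)\lesssim\delta$.*

*Proof.* The upper right entry of $A_H^k$ is
$$b=\sum_{i=1}^kN^{-i}N^{-h(k-i)}\in[N^{-k},2N^{-k}].$$
Thus $\|A_H^kA_V^l\|\lesssim N^{-k-l}=\delta$, which gives the diameter bound. The points in question are
$$(u+by,\ N^{-hk}y),\qquad u\in X_k,\quad y\in N^{-l}\{0,\dots,N^l-1\}.$$
Consider two different pairs $(u,y)$ and $(\tilde u,\tilde y)$.

- If $u=\tilde u$, the first coordinates differ by at least $bN^{-l}\ge\delta$.
- If $|y-\tilde y|\ge\frac18N^{-(m-1)k}$, the second coordinates differ by at least $\delta/8$.
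- Otherwise $u\ne\tilde u$ and $b|y-\tilde y|\le\frac14N^{-mk}$. By (3.5), the first coordinates differ by at least $\frac14N^{-mk}\ge\delta/4$. ∎

These $\delta^{-\gamma}$ points lie in $K$, so $\overline{\dim}_BK\ge\gamma$. Together with §3.2, this already shows that $K$ has no box dimension when $M$ and $N$ are large.

### 3.4 The measure

Keep the notation of §3.3. Each $w\in\mathcal W$ has weight $2^{-n}/L$. Hence
$$\nu\ge2^{-n}\mu,\qquad\text{where }\ \mu=\frac1L\sum_{w\in\mathcal W}f_w\nu .$$
By Lemma 4, a ball of radius $\delta$ meets boundedly many of the sets $f_w(K)$, $w\in\mathcal W$. Its $\mu$-mass is therefore at most $C/L$.

If $\#S\le L/(2C)$, the $\delta$-neighbourhood of $S$ has $\mu$-mass at most $1/2$. It follows that
$$e_{\lfloor L/(2C)\rfloor,\,r}(\nu)\ge2^{-(n+1)/r}\delta .$$
Letting $j\to\infty$ gives $\overline D_r(\nu)\ge\gamma/(1+\kappa/r)$.

For the dyadic squares $Q$ with diameter in $(\delta/2,\delta]$, and for $0\le q<1$, we have
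$$\sum_Q\nu(Q)^q\ge2^{-nq}\sum_{\mu(Q)>0}\mu(Q)\,\mu(Q)^{q-1}\ge2^{-nq}(L/C)^{1-q}.$$
This gives the bound on the $L^q$-spectrum in Proposition 2.

### 3.5 A lower bound at all scales

Fix $k$ as in (3.5). Now let $l$ be the least integer with
$$a:=N^{-k-Ml}\le N^{-mk}/(8m),$$
and put $c=N^{-hk-l}$. The words of type $H^kV^l$ whose $V$-digits are all zero give the maps
$$z\mapsto A_H^kA_V^lz+(u,0),\qquad u\in X_k .$$

Their $n$-fold compositions have a common linear part and horizontal translations $\sum_{i=0}^{n-1}a^iu_i$. If two sequences $(u_i)$ first differ at index $i$, the translations differ by at least
$$a^i\big(\tfrac12N^{-mk}-2ma\big)\ge a^n .$$
The images of $I$ are thus $N^{mkn}$ horizontal translates, by $a^n$-separated amounts, of one segment with $y$-projection $[0,c^n]$.

Intersect these segments with the horizontal lines at heights in $a^n\mathbb Z$. This gives an $a^n$-separated subset of $K$ with at least $(N^{mk}c/a)^n$ points. Since this holds for every $n$,
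$$\underline{\dim}_BK\ge1+\frac{mk-hk-l}{k+Ml}.$$
As $k\to\infty$ we have $l/k\to(m-1)/M$. Hence $\underline{\dim}_BK\ge\alpha-1/M$.

### 3.6 The Hausdorff dimension

Put $\theta=\sqrt{m/M}$. For a type $\omega$ of length $n$, let $E_\omega$ be the union of the sets $f_w(R)$ with $w$ of type $\omega$. We claim that $E_\omega$ is covered by $\lesssim\delta_\omega^{-1-\theta}$ squares of some side $\delta_\omega\le N^{-n}$.

If $v\le\theta n$, take $\delta_\omega=N^{-\eta}$. The set $E_\omega\subset R$ lies in $N^v\le\delta_\omega^{-\theta}$ horizontal strips of height $\delta_\omega$, and the claim follows.

If $v>\theta n$, take $\delta_\omega=N^{-\xi}$. Then $\theta\xi\ge M\theta^2n=mn$, so there are at most $N^{mn}\le\delta_\omega^{-\theta}$ words of type $\omega$. Each $f_w(R)$ lies within $(m+1)\delta_\omega$ of the segment $f_w(I)$, which has length at most one. The claim follows again.

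For $s>1+\theta+\kappa$, the resulting cover of $K$ has total $s$-dimensional cost
$$\lesssim\sum_{|\omega|=n}\delta_\omega^{\,s-1-\theta}\le2^nN^{-n(s-1-\theta)}\longrightarrow0 .$$
So $\dim_HK\le1+\theta+\kappa$. This completes the proof of Proposition 2. ∎

### 3.7 Proof of Theorem A

Any probability measure with compact support $K$ satisfies
$$\underline D_r\le\underline{\dim}_BK,\qquad \liminf_n\beta_n(q)\le(1-q)\,\underline{\dim}_BK\quad(0\le q<1). \tag{3.6}$$
The first inequality follows from $e_{n,r}\le e_{n,\infty}$, and the second from Hölder's inequality.

Choose $M,N$ with $\sqrt{m/M}\le\varepsilon/4$ and $\kappa\le\varepsilon^2/4$. Proposition 2 and (3.6) give the theorem for $d=2$, with $\varepsilon/2$ in place of $\varepsilon$ in (1).

Let $d\ge3$. List the planar maps as $f_1,\dots,f_J$, fix a unit vector $e\in\mathbb R^{d-2}$, and put
$$\tilde f_i(z,\zeta)=(f_i(z),\ \lambda\zeta+ie),\qquad (z,\zeta)\in\mathbb R^2\times\mathbb R^{d-2}.$$
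For small $\lambda>0$, the system in the second factor is strongly separated and its attractor $F$ has box dimension at most $\varepsilon/2$. Then $\{\tilde f_i\}$ satisfies the SSC. Its attractor lies in $K\times F$ and projects onto $K$. So each of the three dimensions increases by an amount between $0$ and $\varepsilon/2$, which proves (1).

The self-affine measure with the same weights projects onto $\nu$. The projection increases neither $e_{n,r}$ nor the dyadic moment sums for $0\le q<1$. The lower bounds in (2) and (3) therefore persist, and the upper bounds follow from (3.6). ∎

## 4. Existence under the strong open set condition

We use three known results.

**(F)** [Fa89, Theorem 4]. Let $E$ be compact. Suppose there is $c>0$ such that, for all $x\in E$ and $0<\rho\le1$, the set $E\cap B(x,\rho)$ contains a similar copy of $E$ with ratio at least $c\rho$. Then $\dim_BE$ exists and equals $\dim_HE$. This applies to all self-similar sets.

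**(BHR1)** [BHR, Theorem 1.1]. Suppose a planar system satisfies the SOSC. Suppose the group $G$ generated by the matrices $A_i/|\det A_i|^{1/2}$ is not relatively compact and preserves no nonempty finite set of lines. Then the Hausdorff and box dimensions of the attractor equal its affinity dimension.

**(BHR2)** [BHR, Proposition 6.6]; see also [BKY, Theorem 2.19]. Suppose a planar system satisfies the SOSC. Suppose its matrices are upper triangular with $a_i>c_i$ for all $i$, and are not simultaneously diagonalizable. Then the Hausdorff dimension of the attractor equals its affinity dimension, which here is the number $s_1$ in (1.1).

Let $\{f_i\}_{i\in\Lambda}$ be a planar system satisfying the SOSC, with open set $U$ and attractor $K$. Put
$$\Delta=\underline{\dim}_BK .$$

If $G$ is relatively compact, then $K$ is self-similar in suitable linear coordinates and (F) applies. This includes the case where $G$ preserves a finite set of at least three lines, since $G$ is then finite. In view of (BHR1), two cases remain after a linear change of coordinates:

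- **Case I.** Every $A_i$ is diagonal or antidiagonal.
- **Case II.** The $A_i$ are upper triangular and not simultaneously diagonalizable.

In the new coordinates $\|A_w\|$ still decays exponentially in $|w|$, which is all we need.

Since $U$ meets $K$, there is a word $o$ with $f_o(K)\subset U$. Fix $\rho>0$ such that the $\rho$-neighbourhood of $f_o(K)$ lies in $U$.

A *class with parameters $(a,c)$* is a nonempty set $W$ of words, all of the same positive length, whose matrices are upper triangular with $a_w=a$ and $c_w=c$.

**Lemma 5.** *Suppose the $y$-projection of $f_o(K)$ has box dimension $s$. Then every class with $a\le c$ satisfies*
$$\#W\cdot c^sa^{\Delta-s}\le1 .$$

*Proof.* Let $w\in W^k$. By (2.1), applied to the alphabet $W$, we have $\|A_w\|\le C_Wkc^k$. So the smaller singular value of $A_w$ is at least $\delta_k:=a^k/(C_Wk)$. The $\rho\delta_k$-neighbourhood of $f_{wo}(K)$ therefore lies in $f_w(U)$.

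The sets $f_w(U)$, $w\in W^k$, are disjoint. Hence a square of side $\delta_k$ meets boundedly many of the sets $f_{wo}(K)$. The $y$-projection of each of these is a copy of that of $f_o(K)$, scaled by $c^k$. For every $\epsilon>0$ we obtain
$$\mathcal N(K,\delta_k)\gtrsim\sum_{w\in W^k}\mathcal N(f_{wo}(K),\delta_k)\gtrsim_{\epsilon,W}(\#W)^k(c/a)^{(s-\epsilon)k}.$$
Since $k^{-1}\log\delta_k\to\log a$, it follows that $\Delta\log(1/a)\ge\log\#W+s\log(c/a)$. ∎

### Case I

Under the rectangular open set condition this case is treated in [Fr].

Let $X,Y$ be the coordinate projections of $K$. If all matrices are diagonal, then $X$ and $Y$ are self-similar. Otherwise each of $X,Y$ contains a similar copy of the other, and the coordinate projections of every cylinder are similar copies of $X$ or $Y$. In both situations (F) shows that $X$ and $Y$ have box dimensions. In the second situation these dimensions are equal.

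Let $\alpha_1(w)\ge\alpha_2(w)$ be the moduli of the nonzero entries of $A_w$. One coordinate projection of $f_w(K)$ has diameter $O(\alpha_2(w))$. The other is a copy of $X$ or $Y$ scaled by $\alpha_1(w)$; call its dimension $s(w)$. For fixed $\epsilon>0$,
$$\mathcal N(f_w(K),\alpha_2(w))\lesssim(\alpha_1(w)/\alpha_2(w))^{s(w)+\epsilon}. \tag{4.1}$$

Let $W$ be a set of words with a common length and a common matrix, and let $w\in W$. Then
$$\#W\cdot(\alpha_1(w)/\alpha_2(w))^{s(w)}\lesssim\alpha_2(w)^{-\Delta}, \tag{4.2}$$
with a constant independent of $W$. For a diagonal matrix this is Lemma 5, with the axes interchanged if necessary. For an antidiagonal matrix, append a fixed antidiagonal letter to every word. This makes the matrix diagonal, changes $\alpha_1$ and $\alpha_2$ by bounded factors, and does not change $s(w)$.

Stop each infinite word at its first prefix $w$ with $\alpha_2(w)\le\delta$. The stopped words have $\alpha_2(w)\asymp\delta$ and length $O(\log(1/\delta))$. Each nonzero entry of $A_w$ is a product of $|w|$ entries of the $A_i$. So the number of possible pairs $(|w|,A_w)$ is bounded by a polynomial in $\log(1/\delta)$.

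By (4.1) and (4.2), $\mathcal N(K,\delta)\lesssim\delta^{-\Delta-2\epsilon}$. Hence $\overline{\dim}_BK=\Delta$.

### Case II

The $y$-projection $Y$ of $K$ is self-similar, of dimension $s$. The $y$-projection of $f_o(K)$ is a similar copy of $Y$. Since $K$ lies in the product of an interval with $Y$, we have $\Delta\le1+s$. Put $s_*=\max(s_1,s_2)$.

**Lower bound.** We first show that every class $W$ with $a>c$ satisfies
$$\#W\cdot\varphi^\Delta(a,c)\le1. \tag{4.3}$$

If such a class exists, then some $A_i$ has distinct eigenvalues. Since the system is not simultaneously diagonalizable, this $A_i$ fails to commute with some $A_j$. Consider the class
$$W_k=\{wvo:\ w\in W^k,\ v\in\{ij,ji\}\}.$$
Its parameters are $(a^ka_{ijo},\,c^kc_{ijo})$, and for large $k$ the first exceeds the second. The corresponding subsystem satisfies the SSC, because $f_{wvo}(K)\subset f_{wv}(U)$.

The matrices $A_{wijo}$ and $A_{wjio}$ are different, but they have the same diagonal, whose two entries are distinct. So they do not commute, and (BHR2) applies to the subsystem. Its attractor lies in $K$ and so has Hausdorff dimension at most $\Delta$. Therefore
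$$2\,(\#W)^k\,\varphi^\Delta(a,c)^k\,\varphi^\Delta(a_{ijo},c_{ijo})\le1 .$$
Taking $k$-th roots and letting $k\to\infty$ gives (4.3).

Next observe that
$$\frac{c^sa^{\Delta-s}}{\varphi^\Delta(a,c)}=(c/a)^{\,s-\max(\Delta-1,0)},$$
and that the exponent is nonnegative. Thus Lemma 5 bounds the larger of the two quantities when $a\le c$, and (4.3) bounds the larger when $a>c$. So every class satisfies both
$$\#W\cdot\varphi^\Delta(a,c)\le1\qquad\text{and}\qquad\#W\cdot c^sa^{\Delta-s}\le1 .$$

Partition $\Lambda^n$ by letter frequencies into at most $(n+1)^{\#\Lambda}$ classes. Sum over the classes, take $n$-th roots, and let $n\to\infty$. We get
$$\sum_i\varphi^\Delta(a_i,c_i)\le1,\qquad\sum_ic_i^sa_i^{\Delta-s}\le1 .$$
By (1.1), $\Delta\ge s_*$.

**Upper bound.** Using the splitting $w=w'w''$ of §2, put
$$\psi(w)=\varphi^{s_*}(a_{w'},c_{w'})\;c_{w''}^{\,s}\,a_{w''}^{\,s_*-s}.$$
By (1.1), the sum of $\psi(w)$ over the words with given $|w'|$ and $|w''|$ is at most one. Hence
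$$\sum_{|w|\le n}\psi(w)\le(n+1)^2. \tag{4.4}$$

If $s_*\ge1$, stop each infinite word at its first prefix with $\sigma(w)\le\delta$. Then $\sigma(w)\asymp\delta$ by (2.3), and
$$\frac{a_{w'}}{c_{w'}}\Big(\frac{c_{w''}}{a_{w''}}\Big)^s=\sigma(w)^{-s_*}\psi(w).$$
If $s_*<1$, stop at the first prefix with $a_w\le\delta$. Then $a_w\asymp\delta$, and
$$\Big(\frac{c_{w''}}{a_{w''}}\Big)^s=a_w^{-s_*}\psi(w).$$

In both cases $|w|\lesssim\log(1/\delta)$ and $c_{w''}/a_{w''}\lesssim1/\delta$. Apply the corresponding bound of Lemma 1 with $E=K$ and exponent $s+\epsilon$. For each stopped word this gives
$$\mathcal N(f_w(K),\delta)\lesssim\log(1/\delta)\,\delta^{-s_*-\epsilon}\,\psi(w).$$
Summing with (4.4) gives $\mathcal N(K,\delta)\lesssim\log^3(1/\delta)\,\delta^{-s_*-\epsilon}$.

Therefore $\overline{\dim}_BK\le s_*\le\Delta$. This proves Theorem B. ∎

**Remark.** Theorem B concerns $r=\infty$. For finite $r$, Theorem A and [KNZ] decide the existence question in every dimension, with and without the SSC, except for strongly separated planar measures. We do not settle that case.

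## References

[Ba] A. Banaji, *Self-affine sets with distinct lower and upper box dimensions*, arXiv:2612.11237.

[BBFLX] S. Baker, A. Banaji, D.-J. Feng, C.-K. Lai, Y. Xiong, *Distinct dimensions for attractors of bi-Lipschitz iterated function systems*, arXiv:2509.22084.

[BHR] B. Bárány, M. Hochman, A. Rapaport, *Hausdorff dimension of planar self-affine sets and measures*, Invent. Math. 216 (2019), 601–659.

[BKK] B. Bárány, A. Käenmäki, I. Kolossváry, *Projections of self-affine sets onto lines*, arXiv:2607.14740.

[BKY] B. Bárány, A. Käenmäki, H. Yu, *Finer geometry of planar self-affine sets*, arXiv:2107.00983.

[Fa88] K. J. Falconer, *The Hausdorff dimension of self-affine fractals*, Math. Proc. Cambridge Philos. Soc. 103 (1988), 339–350.

[Fa89] K. J. Falconer, *Dimensions and measures of quasi self-similar sets*, Proc. Amer. Math. Soc. 106 (1989), 543–554.

[Fe] D.-J. Feng, *Gibbs properties of self-conformal measures and the multifractal formalism*, Ergodic Theory Dynam. Systems 27 (2007).

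[Fr] J. M. Fraser, *On the packing dimension of box-like self-affine sets in the plane*, Nonlinearity 25 (2012), 2075–2092.

[HR] M. Hochman, A. Rapaport, *Hausdorff dimension of planar self-affine sets and measures with overlaps*, J. Eur. Math. Soc. 24 (2022), 2361–2441.

[Ju] N. Jurga, *Nonexistence of the box dimension for dynamically invariant sets*, Anal. PDE 16 (2023), 2385–2399.

[KNZ] M. Kesseböhmer, A. Niemann, S. Zhu, *Quantization dimensions of compactly supported probability measures via Rényi dimensions*, Trans. Amer. Math. Soc. 376 (2023).

[KS] I. Kolossváry, K. Simon, *Triangular Gatzouras–Lalley-type planar carpets with overlaps*, Nonlinearity 32 (2019).

[KZ] M. Kesseböhmer, S. Zhu, *On the quantization for self-affine measures on Bedford–McMullen carpets*, Math. Z. 283 (2016).

[PS] Y. Peres, B. Solomyak, *Existence of $L^q$ dimensions and entropy dimension for self-conformal measures*, Indiana Univ. Math. J. 49 (2000).
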